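\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\dist}{d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Logarithmic separation: a short proof]{A short proof of logarithmic separation for hyperbolic apex-minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
MacManus and Miraftab proved that hyperbolic apex-minor-free graphs have at most logarithmic separation profile. We deduce this from the linear grid-minor theorem by a short elementary argument, which also gives linear dependence on the hyperbolicity constant.
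\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Schramm, and Tim\'ar \cite{BST} proposed to study an infinite graph through the cost of cutting its finite subgraphs into balanced pieces. This cost is recorded by the following function.

\begin{definition}[Separation profile]
For a finite graph $H$, let $\cut(H)$ be the least size of a set $S\subset V(H)$ such that no component of $H-S$ has more than $|V(H)|/2$ vertices. The \emph{separation profile} $\sep_\Gamma(n)$ of a graph $\Gamma$ is the largest value of $\cut(H)$ over the subgraphs $H\subset\Gamma$ with at most $n$ vertices.
\end{definition}

They asked whether every hyperbolic planar graph has at most logarithmic profile \cite[Question~4.5]{BST}. MacManus and Miraftab \cite[Thm.~A]{MM} showed that it does, and that planarity can be weakened to the exclusion of an apex minor. Here a graph is \emph{apex} if deleting some vertex makes it planar. The purpose of this note is to give a simpler proof of their theorem, in the following sharper form.

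\begin{alphtheorem}\label{thm:apex}
For each finite apex graph $A$ there is a constant $C_A>0$ with the following property. If $\delta\geq0$ and $\Gamma$ is a connected $\delta$-hyperbolic graph with no $A$ minor, then
\[
\sep_\Gamma(n)\leq C_A(1+\delta\log_2 n)\qquad\text{for all }n\geq1.
\]
\end{alphtheorem}

The bound in \cite{MM} is $C(A,\delta)\log_2(n+1)$, and it follows on taking $C(A,\delta)=C_A(1+\delta)$. As there, no assumption is made on vertex degrees.

Linear dependence on $\delta$ was obtained in \cite[Thm.~B]{MM} for planar graphs, by a second argument giving $60+120\delta\log_2n$. Our method recovers this as well, with the constants halved.

\begin{alphtheorem}\label{thm:planar}
If $\Gamma$ is planar and $\delta$-hyperbolic, then
\[
\sep_\Gamma(n)\leq 30+60\delta\log_2 n\qquad\text{for all }n\geq1.
\]
\end{alphtheorem}

Both proofs work by bounding tree-width. The next statement, which sharpens \cite[Cor.~C]{MM}, can therefore be read off from the proof of Theorem~\ref{thm:apex}.

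\begin{alphcor}\label{cor:tw}
In the setting of Theorem~\ref{thm:apex}, every subgraph $H\subset\Gamma$ with $n\geq1$ vertices has $\tw(H)\leq C_A(1+\delta\log_2n)$.
\end{alphcor}

The case $H=\Gamma$ follows from work of Chepoi \textit{et al.} \cite{CDEHV} and Coudert--Ducoffe--Nisse \cite{CDN}. The difficulty in general is that $H$ need not inherit the hyperbolicity of $\Gamma$.

\subsection{Outline}

The proof in \cite{MM} restores hyperbolicity by enlarging $H$ to a quasi-isometrically embedded hull of polynomial size. It then applies the quasi-isometry invariance of hyperbolicity, Gromov's tree approximation lemma, and the comparison of tree-width with tree-length from \cite{CDN}. That comparison rests on a strengthening, for apex-minor-free graphs, of the linear grid-minor theorem; see \cite{FGT}.

We use none of these steps. Our one substantial input is the linear grid-minor theorem itself (Theorem~\ref{thm:grid}), which involves neither distances nor apex graphs. It reduces the problem to excluding a large grid minor from an $n$-vertex subgraph of $\Gamma$. With $r\approx1+2\delta\log_2n$, this takes two observations.
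\begin{enumerate}
\item In a grid minor supported on at most $n$ vertices, some set of $\Gamma$-diameter at most $r$ meets every row or every column (Proposition~\ref{prop:transversal}). It is found by looking at the row or column farthest from a base point.
\item If the grid is much larger than $r$, and one vertex is within distance $r$ of all rows of its central block, then $A$ is a minor of $\Gamma$ (Proposition~\ref{prop:apex}). A few short paths from that vertex serve as the apex, and they damage too little of the grid to matter.
\end{enumerate}

Several of the ideas have earlier sources. Examining the centre of a grid minor in the ambient metric is the strategy of the planar proof in \cite[\S5]{MM}, which uses geodesic loaded cycles and the Jordan curve theorem. The estimate behind (1) is Gromov's bisection argument \cite{Gromov}, applied much as Chepoi \textit{et al.} apply it to layering partitions \cite{CDEHV,CDEHVX}. One could also obtain (1) from the tree-decomposition of \cite[Prop.~3.2]{MM}, but the direct proof is shorter. The closest precedent for (2) is the work of Hendrey and Wood \cite{HW} on Eppstein's theorem \cite{Eppstein}, from which we take the idea of choosing part of a grid at random so as to avoid short paths to the apex. They assume that every vertex of the grid is close to a common centre, whereas (1) supplies only one such vertex in each row.

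\section{Preliminaries}

\subsection{Graphs}

Graphs are simple and may be infinite. A \emph{model} of a finite graph $G$ in $\Gamma$ is a family of disjoint, finite, non-empty, connected sets $B_v\subset V(\Gamma)$, $v\in V(G)$, called \emph{branch sets}, with an edge between $B_u$ and $B_v$ whenever $uv\in E(G)$. If there is a model, then $G$ is a \emph{minor} of $\Gamma$, written $G\prec\Gamma$.

Let $Q_m$ be the $m\times m$ grid, with the vertex $(i,j)$ in row $i$ and column $j$. Every finite planar graph is a minor of some $Q_m$ \cite[(1.3), (1.4)]{RST}. The \emph{rows} and \emph{columns} of a model $(B_{ij})$ of $Q_m$ are the sets $\bigcup_jB_{ij}$ and $\bigcup_iB_{ij}$. They are connected, and each row meets each column. If $m-k\geq0$ is even, the \emph{central $k\times k$ block} is the model of $Q_k$ formed by the $B_{ij}$ with $(m-k)/2<i,j\leq(m+k)/2$.

A \emph{tree-decomposition} of a finite graph $H$ assigns a \emph{bag} $\beta(v)\subset V(H)$ to each node $v$ of a finite tree, so that each edge of $H$ lies in a bag and the nodes whose bags contain any given vertex form a non-empty subtree. The \emph{tree-width} $\tw(H)$ is the least possible size of a largest bag, minus one. We need the following standard inequality \cite{RS}.

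\begin{lemma}\label{lem:cut}
Every finite non-empty graph $H$ has $\cut(H)\leq\tw(H)+1$.
\end{lemma}

\begin{proof}
Root an optimal tree-decomposition, and let $U_v$ be the union of the bags at $v$ and its descendants. Take a deepest node $v$ with $|U_v|>|V(H)|/2$. A component of $H-\beta(v)$ either lies in $U_w$ for a child $w$ of $v$, or is disjoint from $U_v$. In both cases it has at most $|V(H)|/2$ vertices.
\end{proof}

The linear grid-minor theorem is due to Demaine and Hajiaghayi. A proof avoiding the graph minor structure theorem was given by Kawarabayashi and Kobayashi.

\begin{theorem}[\cite{DH,KK}]\label{thm:grid}
For every finite graph $A$ there is a constant $c_A>0$ such that, for all $m\geq1$, every finite graph with neither $A$ nor $Q_m$ as a minor has tree-width at most $c_Am$.
\end{theorem}

\subsection{Hyperbolicity}

Distances and diameters always refer to the path metric $\dist$ of the ambient graph $\Gamma$. With the same normalisation as \cite{MM}, we call $\Gamma$ \emph{$\delta$-hyperbolic} if
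\begin{equation}\label{eq:four}
\dist(x,y)+\dist(w,o)\leq\max\{\dist(x,w)+\dist(y,o),\ \dist(w,y)+\dist(x,o)\}+2\delta
\end{equation}
whenever the vertices $x,y,w,o$ lie in the same component.

\section{Grid transversals from hyperbolicity}

This section contains our only use of hyperbolicity. Let $\Gamma$ be $\delta$-hyperbolic. Since a path or a grid model lies in one component, we may assume here that $\Gamma$ is connected. Fix a vertex $o$ and call $|x|:=\dist(o,x)$ the \emph{height} of $x$. We start with the classical bisection estimate.

\begin{lemma}\label{lem:bisect}
Let $\ell,s\geq0$ be integers. If $x$ and $y$ are joined by a path with at most $2^s$ edges whose vertices all have height at least $\ell$, then
\[
\dist(x,y)\leq|x|+|y|-2\ell+1+2\delta s.
\]
\end{lemma}

\begin{proof}
For $s=0$ the left side is at most $1$ and the right side is at least $1$. For $s\geq1$, split the path at a vertex $w$ into two paths with at most $2^{s-1}$ edges each. By induction, both terms in the maximum in \eqref{eq:four} are at most $|x|+|y|+|w|-2\ell+1+2\delta(s-1)$. Now subtract $|w|$ from both sides of \eqref{eq:four}.
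\end{proof}

For an integer $n\geq1$, put $r(n):=\lfloor1+2\delta\lceil\log_2n\rceil\rfloor$. As $\lceil\log_2n\rceil\leq2\log_2n$, we have
\begin{equation}\label{eq:r}
1\leq r(n)\leq1+4\delta\log_2n.
\end{equation}

\begin{proposition}\label{prop:transversal}
Suppose a model of $Q_k$ in $\Gamma$ uses at most $n$ vertices. Then some set of diameter at most $r(n)$ meets all of its rows or all of its columns.
\end{proposition}

\begin{proof}
Among all rows and columns, choose $X$ with $\ell:=\dist(o,X)$ as large as possible. By symmetry, suppose that $X$ is a column. Each row contains a vertex of $X$, which has height at least $\ell$. By the choice of $X$, it also contains a vertex of height at most $\ell$. Follow a path within the row from the former towards the latter, and stop at the first vertex of height $\ell$.

The stopping points form a set which meets every row. The paths followed, together with $X$, span a connected subgraph with at most $n$ vertices, all of height at least $\ell$. By Lemma~\ref{lem:bisect} with $s=\lceil\log_2n\rceil$, any two stopping points are at distance at most $r(n)$.
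\end{proof}

\section{Separation profiles via short paths}

We now turn the transversal of Proposition~\ref{prop:transversal} into an apex minor, and so prove Theorem~\ref{thm:apex}.

\subsection{An apex over one column}

Let $W_t$ be the grid with $t$ rows and $2t$ columns, together with an extra vertex adjacent to every vertex of column $t$. These graphs contain all apex graphs as minors, by the familiar two-page book embedding of the grid (see \cite{CLR}).

\begin{lemma}\label{lem:universal}
For every finite apex graph $A$ there is $t\geq2$ with $A\prec W_t$.
\end{lemma}

\begin{proof}
Choose $a\in V(A)$ and $s\geq2$ with $A-a\prec Q_s$, and let $t=s^2$. It suffices to find a subdivision of $Q_s$ in the $t\times2t$ grid with all vertices of $Q_s$ placed in column $t$.

List the vertices of $Q_s$ row by row, alternately forwards and backwards, and place the $i$th at $(i,t)$. The horizontal edges of $Q_s$ become edges of column $t$. The edges between rows $p$ and $p+1$ of $Q_s$ must join $(ps+1-j,t)$ to $(ps+j,t)$ for $1\leq j\leq s$. Route the $j$th of them $j$ steps sideways, then vertically, then $j$ steps back, on the right if $p$ is odd and on the left if $p$ is even. Routes with the same $p$ are nested, and routes on the same side with different $p$ use disjoint sets of rows. Hence all routes are internally disjoint.
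\end{proof}

\subsection{Building the apex}

The next statement holds in any graph.

\begin{proposition}\label{prop:apex}
Let $t\geq2$ and $r\geq1$ be integers, and let $k=t(tr+1)$. Suppose that a graph $\Gamma$ contains a model of $Q_{3k}$, and a vertex $z$ within distance $r$ of every row of the central $k\times k$ block. Then $W_t\prec\Gamma$.
\end{proposition}

\begin{proof}
Contracting the branch sets does not increase distances, so we may assume that $Q_{3k}$ is a subgraph of $\Gamma$. For each $i\in J:=\{k+1,\dots,2k\}$, take a path $P_i$ of length at most $r$ from $z$ to a vertex $(i,j)$ with $j\in J$.

First we choose rows. Call an ordered pair $(i,i')$ of distinct elements of $J$ \emph{bad} if $P_i$ meets row $i'$ of $Q_{3k}$. Each $P_i$ has at most $r$ vertices besides its last, so there are at most $kr$ bad pairs. The expected number of bad pairs in a uniformly random $t$-element subset of $J$ is thus at most
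\[
kr\cdot\frac{t(t-1)}{k(k-1)}\leq\frac{t^2r}{k}<1.
\]
Fix a $t$-element set $I\subset J$ containing no bad pair.

Next we choose columns. The paths $P_i$, $i\in I$, have at most $tr$ vertices outside the central block in total. The first $k$ columns of $Q_{3k}$ split into $tr+1$ strips of $t$ consecutive columns, so one such strip $L$ avoids all these paths. So does a strip $R$ of $t$ consecutive columns among the last $k$.

For $i\in I$, let $S_i$ be the part of row $i$ strictly between $L$ and $R$, and put $F=L\cup R\cup\bigcup_{i\in I}S_i$; see Figure~\ref{fig:apex}. By our choices, $P_i$ ends in $S_i$ and meets $F$ only in $S_i$. As $z$ lies on all $t\geq2$ of these paths, $z\notin F$. Cut each of them off just before it first enters $F$. The union $Z$ of the resulting paths is connected, is disjoint from $F$, and has a neighbour in every $S_i$.

Contract $Z$ to a vertex, and contract each $S_i$ into the vertex of row $i$ in the last column of $L$. In each column of $L$ and $R$, contract vertical edges so that only the $t$ vertices in the rows indexed by $I$ remain. The resulting graph contains $W_t$.
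\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.1,yscale=0.75]
\fill[gray!30] (0.6,0) rectangle (1.1,6);
\fill[gray!30] (4.7,0) rectangle (5.2,6);
\draw (0,0) rectangle (6,6);
\draw[dashed] (2,2) rectangle (4,4);
\foreach \y in {2.35,3,3.65} \draw[very thick] (1.1,\y)--(4.7,\y);
\draw[white,line width=5pt] (3,5.2)--(3,3.2);
\draw[white,line width=5pt] (3,5.2) to[out=-30,in=90] (3.7,3.9)--(3.7,2.55);
\draw[blue,thick] (3,5.2) to[out=210,in=90] (2.3,3.65);
\draw[blue,thick] (3,5.2)--(3,3);
\draw[blue,thick] (3,5.2) to[out=-30,in=90] (3.7,3.9)--(3.7,2.35);
\foreach \x/\y in {3/5.2,2.3/3.65,3/3,3.7/2.35}
  \node[circle,fill=blue,inner sep=1.4pt] at (\x,\y) {};
\node[above] at (3,5.2) {$z$};
\node at (0.85,0.8) {$L$};
\node at (4.95,0.8) {$R$};
\node[below] at (1.55,2.35) {$S_i$};
\node[blue] at (3.9,4.7) {$P_i$};
\end{tikzpicture}
\caption{The proof of Proposition~\ref{prop:apex}, with the central block dashed. Each chosen path avoids both strips and the other chosen rows.}
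\label{fig:apex}
\end{figure}

\subsection{Deducing Theorem~\ref{thm:apex}}

It remains to combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:apex} and Corollary~\ref{cor:tw}]
Take $t$ from Lemma~\ref{lem:universal}. Let $H\subset\Gamma$ be a non-empty subgraph with at most $n$ vertices, and put $r=r(n)$ and $k=t(tr+1)\leq2t^2r$.

Suppose that $H$ contains a model of $Q_{3k}$, and apply Proposition~\ref{prop:transversal} to its central $k\times k$ block. After transposing the grid if necessary, we find a vertex within distance $r$ of every row of that block. Proposition~\ref{prop:apex} then gives $A\prec W_t\prec\Gamma$, a contradiction.

Thus $H$ has neither $A$ nor $Q_{3k}$ as a minor. By Theorem~\ref{thm:grid} and \eqref{eq:r},
\[
\tw(H)\leq3c_Ak\leq6c_At^2r\leq24c_At^2(1+\delta\log_2n).
\]
By Lemma~\ref{lem:cut}, both statements hold with $C_A=24c_At^2+1$.
\end{proof}

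\section{Separation profiles via nested cycles}

Planar graphs exclude the apex graph $K_5$, so they are covered by Theorem~\ref{thm:apex}. This section is needed only for the explicit constants of Theorem~\ref{thm:planar}.

\subsection{Crossing the central block}

In a planar graph, a single short path across the central block is already impossible.

\begin{lemma}\label{lem:planar}
Let $r\geq1$ be an integer. For any model of $Q_{3r+4}$ in a planar graph, the first and last rows of the central $(r+2)\times(r+2)$ block are at distance greater than $r$.
\end{lemma}

\begin{proof}
As before, contract the branch sets. Suppose that a path $P$ of length at most $r$ joins a vertex $u$ in the first row of the block to a vertex $v$ in the last. For $1\leq i\leq r$, the grid vertices at $\ell_\infty$-distance $i$ from $u$ form a cycle. These $r$ cycles are disjoint, avoid the boundary of the grid, and have $u$ strictly inside and $v$ strictly outside. Since $P$ has at most $r-1$ interior vertices, it misses one of them, say $C$.

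The grid vertices inside $C$ form a connected set $U$, and those outside form a connected set $U'$. Partition $V(C)$ into three arcs, each containing the midpoint of a side. The arcs are pairwise adjacent, and each is adjacent to both $U$ and $U'$. Some subpath of $P$ joins $U$ to $U'$ and has no interior vertex in the grid. This produces a $K_5$ minor, contrary to planarity.
\end{proof}

\subsection{Deducing Theorem~\ref{thm:planar}}

In place of Theorem~\ref{thm:grid} we use an explicit bound of Grigoriev.

\begin{theorem}[\cite{Grigoriev}]\label{thm:planargrid}
For $m\geq2$, a finite planar graph with no $Q_m$ minor has tree-width at most $5m-6$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Let $H\subset\Gamma$ be non-empty with at most $n$ vertices, and put $r=r(n)$. If $H$ contained a model of $Q_{3r+4}$, then Proposition~\ref{prop:transversal}, applied to the central $(r+2)\times(r+2)$ block, would contradict Lemma~\ref{lem:planar} for the model or its transpose. Hence Lemma~\ref{lem:cut}, Theorem~\ref{thm:planargrid}, and \eqref{eq:r} give
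\[
\cut(H)\leq5(3r+4)-5=15r+15\leq30+60\delta\log_2n.\qedhere
\]
\end{proof}

\end{document}
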